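\documentclass[11pt]{article}
\usepackage{amsmath, amssymb, amsthm}
\usepackage{hyperref}

\title{Endomorphisms of singular varieties and Fano fibrations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\def\C{\text{\bf C}}
\def\P{\text{\bf P}}
\def\Q{\text{\bf Q}}
\def\R{\text{\bf R}}
\def\Z{\text{\bf Z}}
\def\cA{\mathcal{A}}
\def\cB{\mathcal{B}}
\def\cE{\mathcal{E}}
\def\cS{\mathcal{S}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\Mov}{Mov}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\ord}{ord}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}
\maketitle

Which normal complex projective varieties have an endomorphism of degree greater than 1? For surfaces, Nakayama reduced this question to klt del Pezzo surfaces of Picard number 1 \cite{Nakayama}. Joshi and Totaro then settled the del Pezzo surfaces with canonical singularities \cite{Totaro}.

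In higher dimensions, the general reductions to the Fano case rely on the equivariant minimal model program of Meng and Zhang \cite{MZ, Meng}. That requires two assumptions. The singularities must be mild, and the endomorphism $f$ must be {\it int-amplified}, meaning that $f^*H-H$ is ample for some ample divisor $H$. Yoshikawa showed that a $\Q$-factorial klt variety with an int-amplified endomorphism has a quasi-\'etale cover which is of Fano type over an abelian variety \cite[Theorem 1.3]{Yoshikawa}. Without the assumption on $f$, there are results for smooth 3-folds \cite{MZ3}, for projective bundles \cite{Amerik}, and for \'etale maps \cite{NZ}.

We make the reduction in all dimensions, with neither assumption. All the ramification of an endomorphism comes from a single variety of Fano type, on which the map is int-amplified.

\begin{theorem}
\label{main}
Let $f$ be a surjective endomorphism of a normal complex projective variety $X$. After replacing $f$ by an iterate, there are normal projective varieties $X'$ and $Y$, a birational morphism $X'\to X$, and an equidimensional surjection $\pi\colon X'\to Y$ with connected fibers, such that $f$ induces endomorphisms $f'$ of $X'$ and $g$ of $Y$ with the following properties.
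\begin{enumerate}
\item The general fibers of $\pi$ are all isomorphic to one variety $F$, which is of Fano type.
\item For some ample divisor $H$ on $X'$, the divisor $f'^*H-H$ is ample on the general fibers. Moreover, $F$ has an int-amplified endomorphism.
\item Every component of the ramification divisor of $f'$ dominates $Y$. The map $g$ is quasi-\'etale in the orbifold sense: $K_Y+\Delta=g^*(K_Y+\Delta)$, where $\Delta=\sum (1-1/n_B)B$ and $n_B$ is the largest multiplicity in $\pi^*B$.
\end{enumerate}
\end{theorem}

In particular, $F$ has positive dimension whenever $f$ is ramified in codimension 1. The birational modification is needed for the cone over an elliptic curve $E$, and $\Delta$ is needed for $(E\times \P^1)/\pm 1$. When $f$ is int-amplified, we can also identify the base. This extends Yoshikawa's description of the general fiber to all normal varieties.

\begin{theorem}
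\label{amplified}
If $f$ is int-amplified, then in Theorem \ref{main} we can arrange that $Y$ is the quotient of an abelian variety $A$ by a finite group, and that the normalization of $X'\times_Y A$ is quasi-\'etale over $X'$.
\end{theorem}

\begin{corollary}
\label{simply}
If the smooth locus of $X$ has finite \'etale fundamental group, then the map $g$ in Theorem \ref{main} is an automorphism. A normal projective variety with an int-amplified endomorphism is of Fano type if and only if its smooth locus has finite fundamental group.
\end{corollary}

These results do not finish the classification. They reduce it to two problems that we do not address: quasi-\'etale endomorphisms that are not int-amplified, and int-amplified endomorphisms of varieties of Fano type. The latter varieties are expected to be finite quotients of toric varieties, as in \cite[Theorem 0.1]{Totaro}; see \cite{JL} for a discussion.

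Since $K_X$ need not be $\Q$-Cartier and $X$ need not be log canonical, we cannot run a minimal model program. Instead, we push a movable curve class forward by the iterates of $f$ and follow the Harder--Narasimhan filtration of the cotangent sheaf. By a theorem of Campana and P\u{a}un, that gives a sequence of fibrations. A Hurwitz-type inequality forces the ramification to be horizontal for many of them, and a recurrence argument then produces an invariant fibration. When that fibration is trivial, we show that $X$ is of Fano type (Theorem \ref{minimal}). Finally, the pieces are assembled using splittings given by the trace map.

\section{Notation}

A normal projective variety $X$ is {\it of Fano type }if there is a klt pair $(X,\Gamma)$ with $-(K_X+\Gamma)$ ample. We write $a_\Gamma$ for log discrepancies, and say {\it sub-klt }when they are positive but $\Gamma$ need not be effective. A finite surjection is {\it quasi-\'etale }if it is \'etale in codimension 1.

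In order to work with generic fibers, we allow maps that move the base field. A {\it system }is a normal, geometrically integral projective variety $X$ of dimension $n>0$ over a field $k$ with $\overline{k}\cong \C$, together with a finite surjective morphism of schemes $f\colon X\to X$ lying over an automorphism of $k$. Surjective endomorphisms of complex projective varieties are finite, and so they give examples. Write $K=k(X)$, $\sigma=f^*\colon K\to K$, and $d=[K:\sigma K]$. Let $\Tr_m,\Nm_m\colon K\to K$ be the trace and norm to $\sigma^mK$, followed by $\sigma^{-m}$. We apply theorems on complex varieties over $\overline{k}$; the filtrations and decompositions that they give are unique, and so they descend to $k$.

A {\it prime }means a prime divisor over $X$, identified with its valuation. A {\it prime of $X$} is one that lies on $X$. All our valuations are positive multiples of primes. Put $f_*w=w\circ\sigma$. For a prime $w$, write $f^m_*w=e_m(w)f^m(w)$, where $f^m(w)$ is a prime and $e_m(w)$ is the ramification index. As $w$ runs over the valuations with $f^m_*w=v$, we have $v(\Tr_m h)\geq \min w(h)$, and $v(\Nm_m h)/d^m$ is a weighted average of the numbers $w(h)$. A prime $w$ is {\it saturated }if, for every $m$, it is the only prime with image $f^m(w)$. In that case $f(w)$ is also saturated.

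For a nonzero rational $r$-canonical form $\omega$, let $\Gamma_\omega=-\frac{1}{r}\dv(\omega)$, and write $a_\omega$ for the log discrepancies of $(X,\Gamma_\omega)$. Then
\begin{equation}
\label{forms}
a_{h\omega}(v)=a_\omega(v)+v(h)/r,\qquad a_{\sigma\omega}(w)=a_\omega(f_*w).
\end{equation}
Let $R$ be the ramification divisor of $f$. A {\it boundary for $f$} is a divisor $\Delta=\sum(1-1/n_D)D$, with $n_D$ positive integers, such that $R_\Delta:=R+\Delta-f^*\Delta$ is effective (compare \cite{Yoshikawa}). Then $K_X+\Delta=f^*(K_X+\Delta)+R_\Delta$, and the corresponding divisor for $f^m$ is $\sum_{j<m}f^{j*}R_\Delta$. Wherever $K_X+\Delta$ is $\Q$-Cartier, we have
\begin{equation}
\label{discrepancy}
a_\Delta(f_*w)=a_\Delta(w)+w(R_\Delta).
\end{equation}

A {\it periodic field }is a field $k\subset L\subset K$, algebraically closed in $K$, with $\sigma^tL\subset L$ for some $t>0$. Over $\C$, an {\it invariant fibration }is an equidimensional surjection $\pi\colon X\to Y$ of normal projective varieties with connected fibers, such that $\pi f=g\pi$ for an endomorphism $g$ of $Y$. A prime is {\it horizontal }if it is trivial on $L=\C(Y)$, and {\it vertical }otherwise. Let $k$ be the direct limit of $L\xrightarrow{\sigma}L\xrightarrow{\sigma}\cdots$, an algebraic extension of $L$ on which $\sigma$ is bijective. Then $X_k=X\times_Y\operatorname{Spec}k$ is a system (if $\dim X>\dim Y$), which we call the {\it generic fiber}. Each element of $k(X_k)$ is sent into $\C(X)$ by a power of $\sigma$. So a periodic field of $X_k$ is algebraic over its intersection with $\C(X)$, which is a periodic field of $X$ containing $L$.

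Let $S$ be a finite set of saturated primes that are exceptional over $X$; usually $S$ will be empty. Choose a resolution $V\to X$ on which they appear, and call the other exceptional divisors {\it irrelevant}. Let $N(X,S)$ be the quotient of $N^1(V)_{\R}$ by the irrelevant divisors, and put $N(X)=N(X,\emptyset)$. The space $N(X,S)$ is independent of $V$. By the negativity lemma, it has dimension $\dim N(X)+|S|$, and it contains the space $N^1(X)_{\R}$ of Cartier classes by pullback. Since $f$ is finite and $S$ is saturated, a morphism $V\to V'$ of resolutions representing $f$ induces maps $f^*$ and $f_*$ between $N(X,f(S))$ and $N(X,S)$, with $f_*f^*=d$. The dimensions agree, and so $f^*$ is an isomorphism, with inverse $\tau:=f_*/d$.

A class is {\it pseudo-effective }if it is a limit of effective classes. Let $H$ be the pullback of a hyperplane by a finite map $X\to\P^n$. An effective divisor $G$ on $X$ is contained in the pullback of its pushforward, which has class $(\deg G)H$. So the class in $N^1(V)$ of the strict transform of $G$ has norm at most a constant times $\deg G$. It follows that every pseudo-effective class in $N(X,S)$ lifts to a pseudo-effective class on $V$, and that a pseudo-effective class of degree zero is a nonnegative combination of $S$. In particular, the pseudo-effective cone contains no line. Ample classes on $X$ lie in its interior.

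Let $\Mov(X,S)$ be the dual cone. Its elements are the movable curve classes on $V$ that vanish on the irrelevant divisors \cite{BDPP}. The map $\alpha\mapsto f_*\alpha:=\alpha\circ f^*$ identifies $\Mov(X,S)$ with $\Mov(X,f(S))$. We write $\alpha_j=f^j_*\alpha$. Finally, $f$ is int-amplified if and only if $\tau^m H\to 0$ for one big class $H$, or equivalently $\tau^m\to 0$ on $N(X)$.

\section{Movable classes}

Fix a system $(X,f)$ and a class $\alpha\in \Mov(X,S)$. A subspace of $\Omega^1_{K/k}$ determines a saturated subsheaf of $\Omega^1_V$, and we use the same name for both. Its degree on $\alpha$ is independent of $V$. Harder--Narasimhan filtrations with respect to $\alpha$ exist, and tensor products of semistable sheaves are semistable modulo torsion \cite{GKP}.

Let $\cA(\alpha)\subset\Omega^1_V$ be the part of the Harder--Narasimhan filtration with slopes $\geq 0$. Its degree $\kappa(\alpha)$ is nonnegative. Its annihilator is the part of $TV$ with positive slopes, which is closed under the Lie bracket for slope reasons. Campana and P\u{a}un showed that a foliation whose slopes are all positive has algebraic leaves with rationally connected closures \cite[Theorem 1.1]{CP}. So $\cA(\alpha)$ is spanned by the differentials of the field
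$$L(\alpha)=\{h\in K: dh\in\cA(\alpha)\},$$
which is algebraically closed in $K$. If $L(\alpha)=k$, then $V_{\overline{k}}$ is rationally connected.

\begin{lemma}
\label{hurwitz}
We have $\sigma L(f_*\alpha)\subset L(\alpha)$. Suppose that this extension is algebraic. Then for every component $D$ of $R$ that is nontrivial on $L(\alpha)$,
$$\kappa(\alpha)\geq\kappa(f_*\alpha)+\alpha\cdot D.$$
\end{lemma}

\begin{proof}
Let $p\colon V\to V'$ represent $f$, and put $\cA'=\cA(f_*\alpha)$. Since $f^*f_*=d$ on $N(X,S)$, we have $p^*(f_*\alpha)=d\alpha$. In characteristic zero, generically finite pullback preserves semistability, by descent of the Harder--Narasimhan filtration from a Galois closure. So all slopes of $p^*\cA'$ on $\alpha$ are nonnegative, and $p^*\cA'\to\Omega^1_V$ lands in $\cA(\alpha)$. That is the first statement.

If the ranks agree, we get a nonzero map $p^*\det\cA'\to\det\cA(\alpha)$, regular outside the irrelevant divisors. It suffices to show that it vanishes on $D$. Some $h\in L(f_*\alpha)$ has nonzero order along $f(D)$. If $t$ is a local equation for $f(D)$, then $t\, dh/h$ is part of a basis of $\cA'$ at the generic point of $f(D)$. Its pullback vanishes along $D$ to order $e_1(D)-1>0$.
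\end{proof}

\begin{lemma}
\label{rigid}
Suppose that $L(\alpha)=k$. Let $N\in N(X,S)$ be pseudo-effective with $\alpha\cdot N=0$. Then $N$ is a nonnegative combination of elements of $S$ and saturated primes of $X$, all of degree zero on $\alpha$. If $N$ is a nef Cartier class on $X$, then $N=0$.
\end{lemma}

\begin{proof}
All slopes of $\Omega^1_V$ are at most $-\mu$, for some $\mu>0$. Let $M$ be a line bundle on $V$, and let $r=h^0(V,M)$. Filter the trivial bundle $H^0(V,M)\otimes O_V$ by the kernels of the maps to the jet bundles of $M$. The $l$th graded piece is a subsheaf of $S^l\Omega^1_V\otimes M$, say of rank $r_l$. Adding up the degrees gives
$$0\leq\sum_l r_l(\alpha\cdot M-l\mu).$$
So the pieces with $l\leq 2(\alpha\cdot M)/\mu$ have total rank at least $r/2$. Since $r_l\leq\binom{l+n-1}{n-1}$, this bounds $r$ in terms of $\alpha\cdot M$.

Lift $N$ to a pseudo-effective $\R$-divisor on $V$. We have shown that $h^0(V,\lfloor tN\rfloor+A)$ is bounded as $t\to\infty$, for every ample divisor $A$. By Nakayama, this implies that $N$ is numerically equivalent to the negative part $N_\sigma(N)$ of its divisorial Zariski decomposition \cite[V.1.12]{Zariski}. That divisor is effective, it is zero when $N$ is nef, and its components are linearly independent in $N^1(V)$ \cite[III.1.10]{Zariski}.

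It remains to show that a prime $G$ of $X$ with $\alpha\cdot G=0$ is saturated. An effective divisor of degree zero on $\alpha$ contains its negative part, and hence is equal to it. So the prime divisors on $V$ of degree zero, which include the irrelevant ones, are linearly independent. The effective divisors $f^{m*}f^m_*G$ and $d^mG$ have the same class in $N(X,S)$. Therefore they are equal, and $G$ is saturated.
\end{proof}

\section{Periodic fields}

In this section, $D$ is a component of the ramification divisor of a system $(X,f)$.

\begin{lemma}
\label{index}
Let $k\subset Q\subset K$ be a field. There are only finitely many $j$ for which some prime $w$ satisfies $f^j(w)=D$ and $0\neq w(Q^*)\subset w(\sigma^{j+1}K^*)$.
\end{lemma}

\begin{proof}
Such a $w$ is a prime of $X$, and the index of $w(Q^*)$ in $\Z$ is a multiple of $e_{j+1}(w)\geq 2$. By generic smoothness of the map from $X$ to a model of $Q$, all but finitely many primes $w$ of $X$ have $w(Q^*)=0$ or $\Z$. So, if there were infinitely many $j$, a single $w$ would occur for infinitely many of them. The orbit of $w$ would then meet $R$ infinitely often, so that $e_{j+1}(w)\to\infty$. That is a contradiction.
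\end{proof}

A {\it chain }is a sequence $L=(L_j)_{j\geq 0}$ of fields $k\subset L_j\subset K$ such that $L_j$ is the algebraic closure in $K$ of $\sigma L_{j+1}$. Let $J(L)$ be the set of $j$ such that $D$ is trivial on $L_j$.

\begin{lemma}
\label{recurrence}
Let $L$ be a chain with $L_0\neq k$ such that $J(L)$ has positive upper density. Then $D$ is trivial on some periodic field other than $k$.
\end{lemma}

\begin{proof}
For chains $L$ and $M$, the algebraic closures of the fields $L_jM_j$ form a chain $LM$. We first show that $J(LM)$ contains all but finitely many elements of $J(L)\cap J(M)$. Let $j\in J(L)\cap J(M)$, and choose a prime $w$ with $f^j(w)=D$. Each of $L_0$ and $M_0$ is a finite extension of a subfield of $\sigma^{j+1}K$ on which $w$ is trivial. Adjoining such a field to $\sigma^{j+1}K$ gives an extension that is unramified at $w$. So $Q=L_0M_0$ satisfies $w(Q^*)\subset w(\sigma^{j+1}K^*)$. If $j\notin J(LM)$, then $w(Q^*)\neq 0$. By Lemma \ref{index}, that happens for only finitely many $j$.

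Now choose $L$ of maximal transcendence degree among the chains for which $J(L)$ has positive upper density. For $t>0$, the shifted chain $L[t]=(L_{j+t})$ has $J(L[t])=J(L)-t$. The translates of a set of positive upper density cannot have all their pairwise intersections of density zero. So $J(L\,L[t])$ has positive upper density for some $t>0$. By maximality, $L[t]=L$. Thus every $L_j$ is periodic, and we take $j\in J(L)$.
\end{proof}

\begin{definition}
A system with a boundary $\Delta$ is {\it minimal }if $R_\Delta\neq 0$ and no component of $R_\Delta$ is trivial on a periodic field other than $k$.
\end{definition}

Minimality passes to iterates. Indeed, if $w$ is trivial on a periodic field $L\neq k$, then $f^j(w)$ is trivial on the periodic field $\sigma^{-j}(L)\neq k$.

\begin{corollary}
\label{key}
Suppose that $(X,\Delta,f)$ is minimal and that $D$ is a component of both $R$ and $R_\Delta$. Let $\alpha^1,\ldots,\alpha^r\in\Mov(X,S)$ satisfy $\inf_j\sum_i\alpha^i_j\cdot D>0$. Then $L(\alpha^i_j)=k$ for some $i$ and $j$.
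\end{corollary}

\begin{proof}
By Lemma \ref{hurwitz}, the transcendence degree of $L(\alpha^i_j)$ is nonincreasing in $j$. So there is a chain $L^i$ with $L^i_j=L(\alpha^i_j)$ for large $j$. Since $\kappa\geq 0$, the same lemma gives
$$\sum_{j\notin J(L^i)}\alpha^i_j\cdot D<\infty.$$
Therefore the sets $J(L^i)$ cover all large integers, and one of them has positive upper density. By Lemma \ref{recurrence} and minimality, that chain is equal to $k$.
\end{proof}

\section{Log canonical places}

We now show that singularities worse than klt produce saturated primes. The log canonicity in the following lemma is due to Broustet and H\"oring in the polarized case \cite{BH}; see also \cite[section 3]{YoshikawaCY}.

\begin{lemma}
\label{places}
Let $(X,f)$ be an int-amplified system with a boundary $\Delta$. Let $U\subset X$ be an open set with $f^{-1}(U)=U$ on which $K_X+\Delta$ is $\Q$-Cartier. Then $(U,\Delta)$ is lc. If it is not klt, then after replacing $f$ by an iterate, there is an lc center $C$, not contained in $R_\Delta$, with the following property. The primes with center $C$ and log discrepancy zero are saturated, and $f$ permutes them.
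\end{lemma}

\begin{proof}
Using a log resolution, choose an effective Cartier divisor $G$ on $X$ such that $a_\Delta(w)\geq -w(G)$ for all $w$ centered on $U$. Let $v$ be centered on $U$. The number $v(\tau^mG)$ is a weighted average of the $w(G)$ with $f^m_*w=v$. So $a_\Delta(v)\geq -v(\tau^mG)$ by \eqref{discrepancy}. The effective $\Q$-Cartier divisors $\tau^mG$ have degree tending to zero, and so $a_\Delta(v)\geq 0$.

By \eqref{discrepancy}, if $a_\Delta(f_*w)=0$, then $a_\Delta(w)=0$ and $w(R_\Delta)=0$. So every lc center is the image of an lc center not contained in $R_\Delta$. There are finitely many lc centers. Hence $f$ permutes them, and none lies in $R_\Delta$. After iterating, $f$ maps each of them to itself. Let $C$ be a maximal lc center, and let $\cS$ be the set of primes with center $C$ and log discrepancy zero. Then $f(\cS)=\cS$ and $f^{-1}(\cS)=\cS$. It remains to show that $f$ is injective on $\cS$.

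Let $\mathfrak{m}$ be the maximal ideal of $O_{X,C}$. Define a metric on $\cS$ by
$$\delta(v,w)=\log\sup_{h}\frac{v(h)}{w(h)}+\log\sup_{h}\frac{w(h)}{v(h)},$$
where $h$ runs over the nonzero elements of $\mathfrak{m}$. This is unchanged by rescaling $v$ or $w$. Since $\sigma\mathfrak{m}\subset\mathfrak{m}$, the map $f$ does not increase distances.

Choose a log resolution on which the inverse image of $C$ is a divisor. The elements of $\cS$ are monomial with respect to divisors of log discrepancy zero, and those divisors have center $C$ by maximality. Normalized by $v(\mathfrak{m})=1$, they therefore lie in the dual complex of the fiber over the generic point of $C$. Boucksom, Favre, and Jonsson showed that on this complex, $v\mapsto v(h)$ is Lipschitz with constant at most $c\ord_{\mathfrak{m}}(h)$, where $c$ is independent of $h$ \cite[Theorem A]{BFJ}. (They consider a closed point of a normal variety over an algebraically closed field. We reduce to that case by viewing $O_{X,C}$ as the local ring of a closed point over a larger field, and passing to the algebraic closure of that field.) Since $v(h)\geq\ord_{\mathfrak{m}}(h)$, it follows that $\delta$ is finite and that the completion of $\cS$ is compact.

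A surjective self-map of a compact metric space that does not increase distances is an isometry \cite{FH}. So $f$ is injective on $\cS$.
\end{proof}

\section{Minimal systems}

The next theorem applies in particular, with $\Delta=0$, to a ramified endomorphism none of whose iterates preserves a nontrivial rational fibration.

\begin{theorem}
\label{minimal}
Let $(X,\Delta,f)$ be a minimal system. After replacing $f$ by an iterate:
\begin{enumerate}
\item We have $f^*H\equiv qH$ for an ample divisor $H$ and an integer $q>1$.
\item There is a klt pair $(X,\Gamma)$ with $\Gamma\geq\Delta$ and $-(K_X+\Gamma)$ ample.
\item Either $X$ is $\Q$-factorial with Picard number 1 and we can take $\Gamma=\Delta$, or there is an effective ample divisor $H$ with $f^*H=qH$ as divisors.
\end{enumerate}
\end{theorem}

\begin{proof}
The divisors $\sum_{j<m}f^{j*}R_\Delta$ have unbounded degree. A component along which $f^m$ is unramified lies in $\Delta$ and has coefficient less than 1. So, after iterating, $R$ and $R_\Delta$ have a common component $D$.

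A ray of $\Mov(X)$ is {\it exposed }if it is the zero set in $\Mov(X)$ of a pseudo-effective class. By Straszewicz's theorem, the exposed rays generate a dense subcone. So we can choose exposed classes $\alpha^1,\ldots,\alpha^r$ that form a basis of $N(X)^*$. The numbers $\sum_i\alpha^i\cdot f^{j*}D$ are bounded away from zero, since $f^{j*}D$ is a nonzero effective integral divisor. By Corollary \ref{key}, there is an exposed class $\alpha$ with $L(\alpha)=k$. In particular, $V_{\overline{k}}$ is rationally connected, and so $N(X)=\operatorname{Cl}(X)\otimes\R$.

Next, we show that the set $\cE$ of saturated primes of $X$ is finite. This is a version of the argument of Jouanolou and Ghys, used in dynamics by Cantat \cite{Cantat}. Suppose that $\cE$ is infinite. Then there are functions $h_1,h_2,\ldots$ whose divisors are linearly independent and supported on $\cE$. By their residues, the forms $dh_i/h_i$ are linearly independent over $k$. For each $m$, the functions $h_i^{d^m}$ and $\sigma^m\Nm_m(h_i)$ have the same divisor, and so $dh_i/h_i$ is defined over $\sigma^mK$. Express these forms in terms of a maximal $K$-linearly independent subset. The coefficients lie in $Q=\bigcap_m\sigma^mK$, and not all of them lie in $k$. Since $\sigma Q=Q$, minimality shows that $D$ is nontrivial on $Q$. Then so is every prime $w$ with $f^j(w)=D$, contradicting Lemma \ref{index}.

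Thus $\cE$ is finite, and after iterating, $f^{-1}(E)=E$ for all $E\in\cE$. By Lemma \ref{rigid}, an exposed ray with $L(\alpha)=k$ is the zero set of a subset of $\cE$. So there are finitely many such rays, and $f_*$ permutes them by Lemma \ref{hurwitz}. After iterating, $f_*\alpha=q\alpha$ for some $q>0$. By Lemma \ref{rigid}, $\alpha$ is positive on all nonzero nef classes. Therefore $f^*/q$ maps a compact slice of the nef cone onto itself, and it generates a bounded group of automorphisms of $N^1(X)_{\R}$. Averaging over the closure of this group gives an ample class $H$ with $f^*H\equiv qH$. Then $q^n=d>1$. After iterating, $q$ is an integer and $H$ can be taken integral. That proves (1). Comparing degrees gives $f^*E=qE$ for $E\in\cE$, and so each such $E$ is a component of both $R$ and $R_\Delta$.

If $\cE$ is empty, then the ray of $\alpha$ is all of $\Mov(X)$, and so $\operatorname{Cl}(X)$ has rank 1. In that case we can take $H$ to be a multiple of $D$. Also, $-(K_X+\Delta)\equiv R_\Delta/(q-1)$ is ample.

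Suppose that $\cE$ is not empty. Let $E\in\cE$, and let $M$ be in the interior of the pseudo-effective cone. Choose $t>0$ such that $M-tE$ is on the boundary, and a nonzero class $\beta\in\Mov(X)$ vanishing on it. Then $\beta_j\cdot E=q^j\beta\cdot E>0$. By Corollary \ref{key} and Lemma \ref{rigid}, some $\tau^j(M-tE)$ is a nonnegative combination of $\cE$. Hence so is $M-tE$. Averaging over $E$, we find that $M$ is a positive combination of all of $\cE$. So $\cE$ spans $N(X)$, and we can take $H$ to be an effective divisor whose components are exactly the elements of $\cE$.

In both cases, the complement $U$ of the divisors in $\cE$ is $\Q$-factorial, and $H$ is supported in $R_\Delta$. We now show that $(U,\Delta)$ is klt. If not, Lemma \ref{places} gives a saturated exceptional prime $v$ whose center $C$ is not contained in $R_\Delta$. Work in $N(X,\{v\})$. Choose $t>0$ such that $H-tv$ is on the boundary of the pseudo-effective cone, and a nonzero movable class $\beta$ vanishing on it. Then $\beta_j\cdot H=q^j\beta\cdot H>0$. The pullback of $H$ does not involve $f^j(v)$, since $C\not\subset H$. So Corollary \ref{key} applies, using $D$ if $\cE$ is empty and some $E\in\cE$ otherwise. As in the previous paragraph, we get
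$$H\equiv G+t'v$$
in $N(X,\{v\})$, with $G$ supported on $\cE$ and $t'\geq t$. Then $H-G$ is a real combination of principal divisors on $X$, and its support does not contain $C$. So it is zero in $N(X,\{v\})$, which contradicts $t'>0$.

That completes the proof when $\cE$ is empty. Otherwise, we still have to find $\Gamma$. Choose $\Gamma_0\sim_{\Q}-K_X$ that agrees with $\Delta$ on $U$. For large $l$, the pair $(X,\Gamma_0-lH)$ is sub-klt. So is $(X,\Gamma_1)$, where $\Gamma_1=\Gamma_0-lH+H'$ and $H'\sim_{\Q}lH$ is a general effective divisor with small coefficients. Write $\Gamma_1=\Gamma_\omega$ and $\omega=h\,\sigma^m\omega$. By \eqref{forms}, the log discrepancies of the form $\Nm_m(h)\omega^{d^m}$ are averages of those of $\omega$, and so they are positive. This form corresponds to the divisor $\Gamma_2=\tau^m(\Gamma_1+R_m)$, where $R_m$ is the ramification divisor of $f^m$. The effective divisor $R_m+\Delta-f^{m*}\Delta$ has coefficient $(q^m-1)/n_E$ along $E\in\cE$. So, for large $m$, we have $\Gamma_1+R_m\geq f^{m*}\Delta+H'$, and hence $\Gamma_2\geq\Delta+\tau^mH'$. Since $\tau^mH'$ is ample, we can take $\Gamma=\Gamma_2-\tau^mH'$.
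\end{proof}

\section{Splittings}

A fibration whose base and fibers are of Fano type need not have total space of Fano type. We use the following condition instead. It is modeled on global $F$-regularity \cite{SS}, with $f$ in place of the Frobenius morphism.

\begin{definition}
A system with boundary $\Delta$ is {\it split }if for every effective divisor $G$ there are $m\geq 0$ and $c\in K$ such that $\Tr_m(c)=1$ and
\begin{equation}
\label{split}
w(c)+a_\Delta(f^m_*w)>w(G)
\end{equation}
for all primes $w$ of $X$. An invariant fibration $(X,\Delta)\to Y$ is {\it split }if the same holds with \eqref{split} required only for the horizontal primes of $X$.
\end{definition}

If no boundary is mentioned, we mean $\Delta=0$, in which case $a_\Delta(f^m_*w)=e_m(w)$. We can always increase $m$ and rescale $c$, so the condition passes to iterates. An invariant fibration is split if its generic fiber is. Indeed, apply to $c\in k\otimes_{\C(Y)}\C(X)$ a $\C(Y)$-linear retraction $k\to\C(Y)$, and divide by $\deg g^m$.

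\begin{lemma}
\label{skoda}
A minimal system has an iterate that is split.
\end{lemma}

\begin{proof}
We follow the algebraic proof of Skoda's theorem \cite[section 9.6]{Lazarsfeld}. Take $H$, $q$, and $\Gamma$ from Theorem \ref{minimal}. Given $G$, we can assume that $H$ is a Cartier divisor with $H\geq G$. The divisor $\tau^mH$ is effective and numerically equivalent to $H/q^m$. So, for large $m$, the divisor $\Gamma'=\Gamma+(n+1)\tau^mH$ has $(X,\Gamma')$ klt and $-(K_X+\Gamma')$ ample.

Let $W$ be a smooth projective model of the Galois closure of $K/\sigma^mK$ on which the embeddings of $K$ give morphisms $p_1,\ldots,p_{d^m}\colon W\to X$. Put $\nu=f^mp_i$ and $H_i=p_i^*H$, so that $H_i\equiv\nu^*H/q^m$. We can assume that the ideal $\sum_iO(-H_i)$ is invertible, say $O(-Z)$, and that $B=K_W-\nu^*(K_X+\Gamma)$ has simple normal crossing support. Here $B$ has coefficient $a_\Gamma(\nu_*u)-1$ along a prime $u$ of $W$. The effective divisors $H_i-Z$ are numerically equivalent and have no common point, and so they are nef. Also, $Z\leq d^{-m}\sum H_i=\nu^*\tau^mH$. Since $(X,\Gamma')$ is klt, it follows that
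$$M:=\lceil B\rceil-(n+1)Z\geq 0.$$

Consider the Koszul complex of the surjection $\bigoplus_iO(Z-H_i)\to O_W$, tensored with $O(M)$. For $l\leq n+1$, each summand of the $l$th term is numerically equivalent to
$$K_W+(\lceil B\rceil-B)-\nu^*(K_X+\Gamma')+(n+1-l)(H_1-Z).$$
By Kawamata--Viehweg vanishing, it has no higher cohomology. So the section $1$ of $O(M)$ lifts to $\bigoplus_iO(M+Z-H_i)$. That is, $1=\sum c_i$ for rational functions $c_i$ on $W$ such that
$$u(c_i)+a_\Gamma(\nu_*u)>u(H_i)$$
for all primes $u$ of $W$. Let $c$ be the sum over $i$ of the trace of $c_i$ along $p_i$. Then $\Tr_m(c)=\deg\nu$, and $w(c)+a_\Gamma(f^m_*w)>w(H)$ for all primes $w$ of $X$. Since $\Gamma\geq\Delta$, the function $c/\deg\nu$ does what we want.
\end{proof}

In the rest of this section, $\pi\colon X\to Y$ is an invariant fibration over $\C$, and $L=\C(Y)$. For a prime $B$ of $Y$, write $\pi^*B=\sum m_DD$. Put $n_B=\max m_D$ and $\Delta=\sum(1-1/n_B)B$.

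\begin{lemma}
\label{base}
After replacing $f$ by an iterate, each component $D$ of a reducible divisor $\pi^*B$ has $f^{-1}(D)=D$. Moreover, for every prime $B$ of $Y$ and every component $D$ of $\pi^*B$,
$$a_\Delta(g^m_*B)=e_m(D)/n_B.$$
Thus $\Delta$ is a boundary for $g$, and the components of $R_\Delta$ are the images of the vertical components of $R$.
\end{lemma}

\begin{proof}
The fields $L$ and $\sigma K$ are linearly disjoint over $\sigma L$. So valuations on them that agree on $\sigma L$ have a common extension to $K$. Therefore $f$ maps the components of $\pi^*B$ onto those of $\pi^*g(B)$. The set of $B$ with $\pi^*B$ reducible is finite, and we see that it contains its inverse image under $g$. So it is equal to its inverse image, and $g$ permutes it. The first statement follows.

We always have $e_m(D)m_{f^m(D)}=m_De_m(B)$. If $\pi^*B$ is reducible, then $g(B)=B$ and $e_m(B)=e_m(D)$. Otherwise, $m_D=n_B$ and $m_{f^m(D)}=n_{g^m(B)}$. In both cases, $e_m(B)/n_{g^m(B)}=e_m(D)/n_B$. That is the formula we want. It says that $B$ has coefficient $(e_1(D)-1)/n_B$ in $R_\Delta$.
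\end{proof}

\begin{lemma}
\label{compose}
In the situation of Lemma \ref{base}, let $Y\to Z$ be an invariant fibration. If $X\to Y$ and $(Y,\Delta)\to Z$ are split, then $X\to Z$ is split.
\end{lemma}

\begin{proof}
Given $G$ on $X$, choose $m_1$ and $c_1$ for $X\to Y$. For an effective divisor $G'$ on $Y$, choose $m_2$ and $c_2\in L$ for $(Y,\Delta)\to Z$. Put $m=m_1+m_2$ and $c=c_1\sigma^{m_1}(c_2)$. Then $\Tr_m(c)=\Tr_{m_2}(c_2)$ is a nonzero constant. For a prime $w$ of $X$ and $w'=f^{m_1}(w)$, we have
$$w(c)+e_m(w)=w(c_1)+e_{m_1}(w)\bigl(w'(c_2)+e_{m_2}(w')\bigr).$$
If $w$ dominates $Y$, then $w'(c_2)=0$, and this exceeds $w(G)$ by the choice of $c_1$. Suppose that $w$ dominates $Z$ but not $Y$, and let $B=\pi(w')$. By Lemma \ref{base}, $B(c_2)+e_{m_2}(w')/n_B>B(G')$. Multiplying by $m_{w'}\leq n_B$, we find that the integer $w'(c_2)+e_{m_2}(w')$ is at least $B(G')+1$. Only finitely many $w$ have $w(c_1)<w(G)$. So \eqref{split} holds for all $w$ that dominate $Z$, if $G'$ is chosen large enough.
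\end{proof}

\begin{lemma}
\label{fibers}
If $\pi\colon X\to Y$ is split, then it satisfies (1) and (2) of Theorem \ref{main}, for some iterate of $f$.
\end{lemma}

\begin{proof}
We can assume that the fibers have positive dimension. Let $H$ be an effective ample Cartier divisor on $X$.

We first show that the general fibers are of Fano type. Using a resolution, choose a rational $r$-canonical form $\omega$ with $a_\omega>0$ on all valuations. Take $m$ and $c$ for a divisor $G\geq H-\Gamma_\omega$, and put $\theta=\omega/c^r$, so that $a_\theta(w)=a_\omega(w)-w(c)$. Fix a valuation $v$, and consider the valuations $w$ with $f^m_*w=v$. Since $\Tr_m(c)=1$, one of them has $w(c)\leq 0$, and hence $a_\theta(w)>0$. If $v$ is a horizontal prime of $X$, then all of them have $a_\theta(w)\leq 1-w(H)$, by \eqref{split}.

Write $\theta=\sigma^m(\omega)/x$. Let $\sigma^m(s_j)$ be the $j$th elementary symmetric function of the $d^m$ conjugates of $x$ over $\sigma^mK$. For $s_j\neq 0$, put $\eta_j=\omega^j/s_j$. The Newton polygon gives $\min_jv(s_j)/j=\min_ww(x)$. So, by \eqref{forms},
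$$\max_j a_{\eta_j}(v)=\max_w a_\theta(w).$$
This number is always positive, and it is at most 1 for the horizontal primes of $X$. Let $\eta=\omega^l/s$, where $l>1$ is sufficiently divisible and $s$ is a general linear combination of the $s_j^{l/j}$. By Bertini's theorem on a log resolution, $(X,\Gamma_\eta)$ is sub-klt. The horizontal part of $\Gamma_\eta$ is effective. For $j=d^m$, the function $s_j$ is a norm, and so $\Gamma_{\eta_j}\geq\tau^mH$ along the horizontal primes. For that $j$ and small $\epsilon>0$, the divisor
$$(1-\epsilon)\Gamma_\eta+\epsilon(\Gamma_{\eta_j}-\tau^mH)$$
restricts on a general fiber to a klt boundary whose log anticanonical class is the ample class $\epsilon\tau^mH$.

Next, let $1/\lambda$ be the spectral radius of $\tau$ on $N(X_k)$, where $X_k$ is the generic fiber. By the Perron--Frobenius theorem, there is a nonzero class $\alpha\in\Mov(X_k)$ with $f_*\alpha=\lambda\alpha$. The ramification divisor of $f^m$ has degree $(1-\lambda^m)\,\alpha\cdot K_{X_k}$ on $\alpha$. By \eqref{split}, these degrees are unbounded. So $\lambda>1$, and $f^{m*}H-H$ is ample on the general fibers for large $m$.

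Finally, we show that the general fibers are isomorphic. Extend a basis for the derivations of $L$ to derivations $\delta_i$ of $K$. Take $m$ and $c$ for a divisor $G$ that bounds their poles. Given a derivation $\partial$ of $L$, there is an $L$-linear combination $\delta$ of the $\delta_i$ with $\delta\sigma^m=\sigma^m\partial$ on $L$. Then
$$\xi(h)=\Tr_m(c\,\delta(\sigma^mh))$$
is a derivation of $K$ that extends $\partial$. If $v$ is a horizontal prime of $X$ and $v(h)\geq 0$, then $v(\xi(h))>-1$ by \eqref{split}. So $\xi$ has no horizontal poles. Since $X$ is normal, a basis of vector fields on some dense open subset of $Y$ lifts to regular vector fields on its inverse image. Their flows \cite{Kaup} show that $\pi$ is analytically locally trivial over that subset. So the general fibers are isomorphic, by isomorphisms that preserve $c_1(H)$. Composing $f^m\colon X_y\to X_{g^m(y)}$ with such an isomorphism gives an int-amplified endomorphism of $X_y$.
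\end{proof}

\section{Conclusions for arbitrary endomorphisms}

We recall Nakayama's Chow reduction \cite{Chow}. Let $L\subset\C(X)$ be a periodic field, and iterate so that $\sigma L\subset L$. The general fibers of the corresponding rational map define points of the Chow variety of $X$. Let $Y$ be the normalization of the closure of these points, and let $X'$ be the normalized graph of $X\dashrightarrow Y$. Then $X'\to Y$ is equidimensional. The rational self-map $g$ of $Y$ satisfies $f_*[X_y]=b\,[X_{g(y)}]$ for a fixed integer $b$. So its graph is finite over $Y$, and $g$ is a morphism by Zariski's main theorem. Thus $f$ lifts to $X'$, and $X'\to Y$ is an invariant fibration with $\C(Y)=L$.

An {\it equivariant model }of $X$ means a normal projective variety with a birational morphism to $X$, to which some iterate of $f$ lifts. If $X'\to Y$ is an invariant fibration and $Y'$ is an equivariant model of $Y$, then the normalized main component of $X'\times_YY'$ is an invariant fibration over $Y'$. It is split if $X'\to Y$ is, since the horizontal primes are the same.

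\begin{proof}[Proof of Theorem \ref{main}]
Consider the split invariant fibrations $X'\to Y$, for all equivariant models $X'$ and all iterates of $f$. The identity of $X$ is one. Call such a fibration {\it optimal }if $\dim Y$ is as small as possible. By Lemmas \ref{base} and \ref{fibers}, it suffices to prove the following statement:
\begin{equation}
\label{optimal}
\text{an optimal fibration has no vertical ramification divisor.}
\end{equation}

Suppose that this fails. Consider all optimal fibrations $X'\to Y$, together with an invariant fibration $Y\to Z$, such that some iterate of $f$ is ramified along a prime of $X'$ that dominates $Z$ but not $Y$. These exist, with $Z$ a point. Choose them with $\dim Z$ maximal, and note that $\dim Z<\dim Y$. After iterating, Lemma \ref{base} gives a boundary $\Delta$ on $Y$ such that some component of $R_\Delta$ dominates $Z$.

The generic fiber of $(Y,\Delta)\to Z$ is a minimal system. Otherwise, some component of $R_\Delta$ would be trivial on a periodic field $M$ with $\C(Z)\subsetneq M\subset\C(Y)$. Take the Chow reduction $Y'\to Z'$ for $M$, and pull $X'\to Y$ back to $Y'$. By Lemma \ref{base}, this gives another choice as above with $\dim Z'>\dim Z$, a contradiction.

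By Lemma \ref{skoda}, $(Y,\Delta)\to Z$ is split after iterating. By Lemma \ref{compose}, $X'\to Z$ is split. That contradicts the optimality of $X'\to Y$.
\end{proof}

If $f$ is int-amplified, then so is its lift to any equivariant model, because $\tau^mH\to 0$ and the pullback of $H$ is big. So is the induced map on the base of an invariant fibration, because pullback is injective on Cartier classes.

\begin{proof}[Proof of Corollary \ref{simply}]
Let $L=\C(Y)$. The extension $L\cdot\sigma^mK$ of $\sigma^mK$ has degree $(\deg g)^m$. It is unramified at the horizontal primes of $X'$, since it comes from the base. It is unramified at the vertical primes, since it is contained in $K$ and Theorem \ref{main}(3) holds. So it defines a connected quasi-\'etale cover of $X$, which is \'etale over the smooth locus by purity. If the \'etale fundamental group of that locus is finite, it follows that $\deg g=1$.

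If in addition $f$ is int-amplified, then $g$ is an int-amplified automorphism, and so $Y$ is a point. Then $X'$ is of Fano type, and hence so is $X$. Conversely, the smooth locus of a variety of Fano type has finite fundamental group, by Braun \cite{Braun}.
\end{proof}

\section{Conclusions for int-amplified endomorphisms}

The remaining point is to show that the base of an optimal fibration is klt. Here there is no ramification, and lc places take over its role.

\begin{lemma}
\label{etale}
Let $(X,f)$ be an int-amplified system with $R=0$ and $K_X$ $\Q$-Cartier. If $X$ is not klt, then some prime of log discrepancy zero is trivial on a periodic field other than $k$.
\end{lemma}

\begin{proof}
After iterating, let $\cS$ be the set of saturated primes given by Lemma \ref{places}. Let $S\subset\cS$ be finite and nonempty, and let $\cB\subset\Omega^1_{K/k}$ be a subspace. Write $c_S(\cB)\in N(X,S)$ for the first Chern class of the corresponding saturated subsheaf of the sheaf of 1-forms on $V$ with log poles along $S$. Then
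\begin{equation}
\label{residue}
\deg_\alpha\cB=\alpha\cdot\Bigl(c_S(\cB)-\sum v\Bigr)
\end{equation}
for $\alpha\in\Mov(X,S)$, where the sum is over those $v\in S$ along which $\cB$ has nonzero residue. Let $\sigma\cB$ be the span of the pullback of $\cB$. Since $f$ is \'etale at the primes of $X$ and log \'etale at those of $S$, we have $c_S(\sigma\cB)=f^*c_{f(S)}(\cB)$. The vanishing of residues is also preserved.

Fix a log resolution $V_0$ with reduced exceptional divisor $D_0$. The sheaf $\Omega^1_{V_0}(\log D_0)$ embeds in $O(H)^{\oplus n}$ for some very ample divisor $H$ on $X$. It generates the log differentials at every prime in $\cS$, because those primes are monomial. So $nH-c_S(\cB)$ is effective, for all $S$ and $\cB$. Applying this to $f^{-m}(S)$ and $\sigma^m\cB$ shows that $n\tau^mH-c_S(\cB)$ is effective. Letting $m\to\infty$, we find that $-c_S(\cB)$ is pseudo-effective.

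Say that $\cB$ is {\it $S$-trivial }if $c_S(\cB)=0$ and $\cB$ has no residues along $S$. For $\alpha$ in the interior of $\Mov(X,S)$, formula \eqref{residue} shows that $\deg_\alpha\cB\leq 0$, with equality exactly when $\cB$ is $S$-trivial. So $\cA_S:=\cA(\alpha)$ is the largest $S$-trivial subspace. It decreases as $S$ grows, and $\sigma\cA_{f(S)}\subset\cA_S$.

We now show that $\cA_S\neq 0$. There is a class $\beta$ on the boundary of $\Mov(X,S)$ that is positive on every element of $S$. Otherwise, $\Mov(X,S)$ would contain all classes that are positive on $S$, and then $H$ would lie in the span of $S$. Also, $X$ has no saturated prime $G$, since the prime divisors $f^m(G)=\tau^mG$ cannot have degree tending to zero. Each $\beta_j$ vanishes on a nonzero pseudo-effective class. So Lemma \ref{rigid} gives that $\cA(\beta_j)\neq 0$ for all $j$.

By Lemma \ref{hurwitz}, for large $j$ the space $\cB=\cA(\beta_j)$ is equal to $\sigma^m\cA(\beta_{j+m})$ for all $m$. Put $c=c_{f^j(S)}(\cB)$. The images of $\tau^mc$ in $N(X)$ are integral and tend to zero, and so $c$ maps to zero in $N(X)$. Since $-c$ is pseudo-effective, it is a nonnegative combination of $f^j(S)$. But $\deg_{\beta_j}\cB\geq 0$, and $\beta_j$ is positive on $f^j(S)$. By \eqref{residue}, $\cB$ is $f^j(S)$-trivial. So $\cA_S$ contains $\sigma^j\cB\neq 0$.

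Choose $S$ such that $\cA_S$ has the least possible dimension. Then $\cA_S\subset\cA_{S'}$ for all $S'$, and so $\sigma\cA_S\subset\cA_S$. Thus $L(\alpha)$ is a periodic field other than $k$. Each $v\in S$ is trivial on it, because $v(h)$ is the residue of $dh/h$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{amplified}]
Let $\pi\colon X'\to Y$ be an optimal fibration, with $\dim Y>0$. An int-amplified map is ramified along every prime divisor $D$ with $f^{-1}(D)=D$, since $\tau^mD\to 0$. So \eqref{optimal} and Lemma \ref{base} show that every $\pi^*B$ is irreducible. Likewise, every equivariant model $Y'\to Y$ is small. Indeed, an iterate permutes the exceptional divisors of $Y'$, and hence the divisors over them in the pullback of $\pi$. That pullback is again optimal, and so \eqref{optimal} rules them out.

Since $K_Y+\Delta=g^*(K_Y+\Delta)$, the class of $K_Y+\Delta$ in $N(Y)$ is zero. So a multiple of it comes from $\operatorname{Pic}^0$ of a resolution. The map induced by $g$ on the Albanese variety of that resolution is int-amplified \cite[Theorem 1.8]{Meng}, and so $g^*-1$ is an isogeny of $\operatorname{Pic}^0$. Therefore $K_Y+\Delta\sim_{\Q}0$.

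Write $\Delta=\Gamma_\omega$ for an $r$-canonical form $\omega$, with $r$ minimal. Taking an $r$th root of $\omega$ gives a cyclic cover $W\to Y$, with ramification index $n_B$ over each $B$, and a volume form $\eta$ on $W$ with no zeros or poles. Since $g^*\omega$ is a constant multiple of $\omega$, the map $g$ lifts to an int-amplified quasi-\'etale endomorphism of $W$ that commutes with the covering group. Every equivariant model of $W$ is small. To see that, dominate it by the normalized graph of its translates under the covering group. The quotient of that graph is an equivariant model of $Y$.

Suppose that $W$ is not klt. By Lemma \ref{places}, it has primes of log discrepancy zero. Choose a periodic field $M\subset\C(W)$, as large as possible, on which one of them is trivial. The Chow reduction $W'\to Z$ for $M$ has $W'$ small over $W$. So $\eta$ has no zeros or poles on $W'$, and $W'$ has the same log discrepancies as $W$. Then Lemma \ref{etale} applies to the generic fiber of $W'\to Z$, contradicting the maximality of $M$.

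Thus $W$ is klt with $K_W\sim 0$. So it is canonical and not uniruled. By Meng, a non-uniruled normal projective variety with an int-amplified endomorphism has a quasi-\'etale cover by an abelian variety \cite[Theorem 1.7]{Meng}. The Galois closure over $Y$ of such a cover of $W$ is \'etale over that abelian variety, and so it is an abelian variety $A$. It has ramification index $n_B$ over each $B$. Since $\pi^*B$ is irreducible of multiplicity $n_B$, Abhyankar's lemma shows that the normalization of $X'\times_YA$ is quasi-\'etale over $X'$.
\end{proof}

\end{document}
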